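# Beating the Hungarian method for real-weighted and Euclidean bipartite matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a Las Vegas algorithm that finds a minimum-cost perfect matching in a bipartite graph with $n$ vertices, $m$ edges and arbitrary real costs in $mn^{6/7+o(1)}$ expected time. This improves the strongly polynomial $\tilde O(mn)$ bound of the Hungarian method by a polynomial factor at every density. The same algorithm computes an exact minimum-length bipartite matching of $n$ points in the plane, with arbitrary real coordinates, in $\tilde O(n^{23/12})$ expected time. This answers the open question of whether that problem has a subquadratic algorithm.

## 1. Introduction

### Previous results

**The assignment problem.** The Hungarian method [Kuh55, EK72] finds a minimum-cost bipartite perfect matching in $O(mn+n^2\log n)$ time [FT87]. To my knowledge, $\tilde O(mn)$ is still the best strongly polynomial bound; it is recorded as such in [KNS25, §1.1.1].

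For integer costs of magnitude at most $C$, the bounds $O(m\sqrt n\log(nC))$ [GT89, OA92] and $m^{1+o(1)}\log C$ [CKL+22, vdB+23] are known. They give no improvement when the costs span many scales, as $2,4,\dots,2^m$ do. For shortest paths with negative real weights, the $mn$ barrier was broken by Fineman [Fin24], and a 2026 preprint reaches almost-linear time [BF26]. This does not speed up the Hungarian method, whose shortest-path computations already take near-linear time each.

**Euclidean bipartite matching.** For red and blue points in the plane, the exact bound went from $O(n^{2.5}\log n)$ [Vai89] to $O(n^{2+\varepsilon})$ [AES99] to $\tilde O(n^2)$ [KMR+20]. Subquadratic exact algorithms are known for bounded integer coordinates [Sha13] and for random point sets of bounded spread [GRS23].

The existence of a subquadratic algorithm for real coordinates is stated as open in [BEG24, §1.2]. Raghvendra, Shirzadian and Sowle [RSS25] state the more general open problem of computing a minimum-cost matching with subquadratically many queries to a dynamic weighted nearest-neighbour structure.

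### New results

Throughout, $G=(A\cup B,E)$ is a bipartite graph on $n$ vertices that has a perfect matching, and $c:E\to\mathbb R$ is its cost function. The notation $\tilde O$ hides powers of $\log n$.

**Theorem 1.** A minimum-cost perfect matching and an optimal dual solution can be computed by a Las Vegas algorithm in $mn^{6/7+o(1)}$ expected time. Real numbers are only added, subtracted, compared, and multiplied or divided by integers. On rational inputs, all intermediate numbers have polynomial length.

In particular, the $n\times n$ assignment problem can be solved in $n^{20/7+o(1)}$ expected time.

A *closest-pair structure* maintains a set $Y$ of vertices with real weights $\omega$ under insertions and deletions. It reports an edge $ab$ inside $Y$ minimizing $c(ab)+\omega(a)+\omega(b)$, or that there is none. It has *cost* $\tau\ge1$ if each operation takes amortized expected time $\tau$, and a given edge and its cost can be looked up in time $\tau$.

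**Theorem 2.** Given a closest-pair structure of cost $\tau$, a minimum-cost perfect matching can be computed by a Las Vegas algorithm in $\tilde O(\tau n^{23/12})$ expected time.

A dynamic additively weighted nearest-neighbour structure gives a closest-pair structure with overhead $O(\log^2 n)$ [Epp95]. So Theorem 2 solves the problem of [RSS25]. For Euclidean distances in the plane, [KMR+20] gives $\tau=\operatorname{polylog}n$ on the usual algebraic real RAM. This yields:

**Corollary 3.** An exact minimum-length bipartite matching of $n$ arbitrary points in the plane can be computed in $\tilde O(n^{23/12})$ expected time.

### Method and credit

The starting point is the tree-depth framework of Iwata, Ogasawara and Ohsaka [IOO17], which extends an idea of Lipton and Tarjan [LT80]. Optimal primal–dual solutions of non-adjacent parts can be united for free, and each deleted separator vertex can be put back by one shortest-path search.

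Our graphs need not have small separators. We therefore apply the framework to the graph of *nearly tight* edges, which shrinks as a scaling algorithm makes the dual solution more accurate. We build the elimination hierarchy while this graph shrinks.

The difficulty is that there may be too many scales. We skip most of them in three steps.

1. We delete separators until the nearly tight graph has small diameter.
2. We predict the dual solution at a much finer scale by summing costs along random short walks. The prediction is accurate at almost every vertex, down to a scale at which a noticeable fraction of the walks disappears.
3. We repair the errors locally. Any error that survives the repair exhibits another small separator.

Counting walks bounds the number of skips. Only $n^{1-\Omega(1)}$ vertices are deleted, and they are put back at the end.

We also use several standard ideas: discarding edges of large reduced cost [Tar85], auctions followed by shortest paths [Ber88, OA92], ball growing [Awe85], size estimation from random orders [Coh97], and local flows with a small sink at every vertex [OZ14, SW19].

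## 2. Preliminaries

Vertices of $A$ are *rows* and vertices of $B$ are *columns*. A *potential* on a vertex set $X$ is a function $y:X\to\mathbb R$, and $\|\cdot\|$ is the maximum norm. The *slack* of an edge and the *value* of $y$ are
$$\sigma_y(ab)=c(ab)-y(a)+y(b),\qquad \operatorname{val}(y)=\sum_{a\in A\cap X}y(a)-\sum_{b\in B\cap X}y(b).$$
The potential is *feasible on $X$* if all edges of $G[X]$ have nonnegative slack. The *threshold graph* $G_y(X,\lambda)$ has vertex set $X$ and the edges of $G[X]$ of slack at most $\lambda$.

A *state* $(X,y,M)$ consists of a feasible potential $y$ on $X$ and a perfect matching $M$ of $G[X]$. Its *gap* is
$$\sigma_y(M)=c(M)-\operatorname{val}(y)\ge0. \tag{1}$$
If the gap is zero, both $M$ and $y$ are optimal for $G[X]$.

### Two implementations

In the **oracle implementation** (Theorem 2), put $q=\lceil n^{1/12}\rceil$ and $Z=\sqrt n$.

In the **explicit implementation** (Theorem 1), we first reduce the degrees. Let $D=\lceil m/n\rceil$. Replace each vertex $v$ by a zero-cost path $v_1u_1v_2\cdots u_{k-1}v_k$, where $k=\lceil\deg(v)/D\rceil$, and give each $v_i$ at most $D$ of the original edges.

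In a perfect matching, the $u_i$ use all but one of the $v_i$, and any one may be left over. So the problem is unchanged. Dual solutions also transfer back: give $v$ the signed sum of the potentials on its path, with plus signs on the $v_i$.

The new graph has $O(n)$ vertices and maximum degree $D+2$, and we again call its order $n$. A search tree on the edges inside $Y$ is a closest-pair structure of cost $\tau=\tilde O(D)$. Put $q=\lceil n^{1/7}\rceil$ and $Z=qn^{o(1)}$.

The explicit implementation uses two published results on digraphs with $m'$ arcs and polynomially bounded integer data:

- Minimum-cost flow can be solved in deterministic time $m'^{\,1+o(1)}$ [vdB+23].
- If there is no negative cycle, single-source distances can be computed in expected time $\tilde O(m')$ [BNW22].

In both implementations, put
$$L=\lceil\log_2n\rceil,\quad h=8qL,\quad \alpha=q^{-4},\quad \Gamma=32n,\quad K=500h\,\Gamma^{L+1}.$$
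Note that $q\ge2$ and $\log K=O(L^2)$. A computation on $s$ vertices is **cheap** if it takes $\tilde O(\tau sZ)$ expected time.

With $O(1)$ structure operations we can find the least-slack edge from a vertex to a dynamic set on the opposite side. Hence a graph search in a threshold graph takes $O(s)$ operations: delete each vertex when it is discovered.

It follows that **maximum matching in a threshold graph is cheap**, also when the threshold is strict or the potential is infeasible. In the oracle implementation, use the $O(\sqrt s)$ phases of Hopcroft–Karp [HK73] with one structure per layer, as in [EIK01]. In the explicit implementation, use the flow algorithm.

## 3. Two primal–dual routines

The first routine is the increment step, extended to allow multiplicities. For $x:E(G[X])\to\mathbb Z_{\ge0}$, let $\deg_x(v)$ be the sum of $x$ over the edges at $v$.

**Lemma 4 (increment).** Suppose that $G[X]$ has a perfect matching $M$, and that for some integer $Q\ge1$ and real $\lambda\ge0$:

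- $y$ is feasible on $X$;
- every edge in the support of $x$ has slack at most $\lambda$;
- every degree of $x$ is at most $Q$.

Call a vertex *full* if its degree is $Q$. Given a non-full vertex $v$, one search updates $x$ and $y$ and preserves these three properties. It increases by one the degrees of $v$ and of one non-full vertex $v^*$ on the other side, and changes no other degree. It visits only $v$, $v^*$, full vertices, and support neighbours of full vertices.

Any sequence of searches starting from $y$ changes the potential by at most $\sigma_y(M)$ in norm.

*Proof.* Assume that $v$ is a row; otherwise exchange the sides and negate $y$. Give each edge $ab$ an arc $a\to b$ of length $\sigma_y(ab)$. If $x(ab)>0$, also add an arc $b\to a$ of length $0$.

Suppose that a set $U$ contains $v$, that all its columns are full, and that it contains all their support neighbours. Then
$$Q|U\cap B|\le\sum_{a\in U\cap A}\deg_x(a)<Q|U\cap A|. \tag{2}$$
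If no non-full column were reachable from $v$, the reachable set would violate Hall's condition by (2). So we may run Dijkstra's algorithm from $v$ until it settles the first non-full column $v^*$, at distance $\rho$.

Let $d(u)=\min(\operatorname{dist}(v,u),\rho)$ and $y'=y+\rho-d$. Then
$$\sigma_{y'}(ab)=\sigma_y(ab)+d(a)-d(b)\ge0.$$
On support edges $d(a)\le d(b)$, so their slack does not increase. The forward edges of the shortest path to $v^*$ get slack $0$. Add one to $x$ on these edges and subtract one on the backward edges of the path.

For $0\le r<\rho$, the set $U_r=\{u:d(u)\le r\}$ satisfies (2). Therefore
$$\operatorname{val}(y')-\operatorname{val}(y)=\int_0^\rho\big(|U_r\cap A|-|U_r\cap B|\big)\,dr\ \ge\ \rho=\|y'-y\|.$$
By (1), the value can increase by at most $\sigma_y(M)$ in total. ∎

To implement the searches, keep all columns in a structure with weights $y(b)$. Insert each settled row with weight $d(a)-y(a)$, delete each settled column, and restore the structure afterwards with the new weights. Keep a symmetric structure for searches from columns. After $O(|X|)$ operations of set-up, a search costs $O(1)$ operations per visited vertex, plus the scanning of support edges at visited full vertices.

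**Lemma 5 (refinement).** Suppose that a state has gap at most $g>0$. With $i$ cheap computations we obtain a state on the same set with gap at most $2^{-i}g$. The potential changes by at most $8g$.

*Proof.* It suffices to halve $g$ while changing the potential by at most $4g$. Let the state be $(X,y,M)$, and put $s=|X|$ and $\varepsilon=g/s$. We find a state whose matching edges all have slack at most $\varepsilon$.

*Oracle implementation.* Put $\ell=\lceil\sqrt s\rceil$. Start with the empty matching and the potential $y+d$, where $d=0$. While some unmatched row $a$ has $d(a)<\ell\varepsilon$, raise $d(a)$ until it equals $\ell\varepsilon$ or some edge $ab$ has slack zero. In the second case, match $a$ to $b$, unmatch the previous partner of $b$, and add $\varepsilon$ to $d(b)$.

Feasibility is preserved, and matched edges have slack exactly $\varepsilon$. Just before $d(b)$ increases, we have $d(b)=d(a)-\sigma_y(ab)\le\ell\varepsilon$. So there are $O(s\ell)$ steps, and $\|d\|\le(\ell+1)\varepsilon\le2g$.

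Suppose that $k$ rows remain unmatched. They have $d=\ell\varepsilon$, unmatched columns have $d=0$, and matched pairs have $d(a)-d(b)\ge-\varepsilon$. Thus
$$g\ge\operatorname{val}(y+d)-\operatorname{val}(y)\ge k\ell\varepsilon-g/2.$$
Hence $k=O(\sqrt s)$ and $\sigma_{y+d}(M)\le3g/2$. Finish with $k$ applications of Lemma 4, taking $Q=1$ and $\lambda=\varepsilon$. The total is $O(s^{3/2})$ operations, and the potential changes by at most $4g$.

*Explicit implementation.* Compute $\bar c(e)=\min(\lfloor\sigma_y(e)/\varepsilon\rfloor,s+1)$ by binary search. Find a perfect matching $M'$ minimizing $\bar c$. Since $\bar c(M')\le\bar c(M)\le s$, no edge of $M'$ was capped.

Form arcs $a\to b$ of length $\bar c(ab)$ for all edges, and $b\to a$ of length $-\bar c(ab)$ for $ab\in M'$. There is no negative cycle, by optimality of $M'$. Compute the least length $d(v)\in[-s,0]$ of a path ending at $v$, allowing the empty path. Then $y-\varepsilon d$ is feasible, has slack below $\varepsilon$ on $M'$, and is within $g$ of $y$. ∎

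## 4. Pieces and random walks

A **piece** is a tuple $(X,y,M,\theta)$ such that:

- $\theta>0$, and $(X,y,M)$ is a state with gap at most $\theta/K$;
- its graph $H=G_y(X,\theta)$ is connected, with diameter at most $h$.

To *defer* a vertex is to delete it until the last stage of the algorithm. A **split** of a set $Y$ partitions it into $Y_1,Y_2$ and defers at most $(3/q)\min(|Y_1|,|Y_2|)$ of its vertices.

**Lemma 6 (decomposition).** Let $(X,y,M)$ be a state with gap at most $\theta/K$, where $\theta>0$. By a sequence of splits, cheap in total, it can be decomposed into pieces with threshold $\theta$ and potential $y$. Every edge between different pieces has slack greater than $\theta$.

*Proof.* The graph $G_y(X,\theta)$ contains $M$. Contract the edges of $M$, and let $Y$ be the set of contracted vertices not yet handled. Grow a breadth-first ball $Y_1$ in $Y$ from any vertex. Stop when the next layer has size at most
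$$\tfrac1q\min(|Y_1|,|Y\setminus Y_1|).$$
Output the ball as a piece, defer that layer, and continue with the rest. Each such step is a split, and no threshold edge joins the ball to the rest. Every discovered vertex is removed, so the total work is $O(|X|)$ operations.

Each growth step multiplies $|Y_1|$ by more than $1+1/q$, or multiplies $|Y\setminus Y_1|$ by less than $1-1/q$. As $|Y|\le2^{L-1}$, there are at most $2q(L-1)+1\le2qL-1$ steps. After uncontracting, the diameter is at most $4(2qL-1)+2\le h$. ∎

From now on, a *walk* in a graph $J$ is a sequence $v_0,\dots,v_h$ of vertices of $J$ in which consecutive vertices are equal or adjacent. Let $w_J(u,v)$ be the number of walks from $u$ to $v$; it is zero if $u$ or $v$ is not in $J$. In a piece, $w_H(u,v)\ge1$ for all $u,v\in X$.

**Lemma 7 (sampling).** Given a piece and a root $r\in X$, a cheap procedure attempts to choose, for every $v\in X$, a walk $W_v$ in $H$ from $r$ to $v$. The walks are stored as $h$ layers of parent pointers. There is an event of probability at least $0.99$, conditional on which all the walks are defined and
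$$\Pr[W_v=W]\le 2/w_H(r,v)\quad\text{for every $v$ and $W$.}$$

*Proof.* Let $\eta=1/(10h)$, and let $N[v]$ be the closed neighbourhood of $v$ in $H$. Let $\mu_0$ be the indicator function of $r$. For $i=1,\dots,h$, compute an estimate $\mu_i(v)$ within a factor $e^{\pm\eta}$ of
$$S_i(v)=\sum_{u\in N[v]}\mu_{i-1}(u).$$
The event in the statement is that all these estimates are accurate. On it, $\mu_h(v)\ge e^{-\eta h}w_H(r,v)$ by induction.

Next, give each $(i,v)$ with $S_i(v)>0$ a random parent $u\in N[v]$, choosing $u$ with probability at most $e^\eta\mu_{i-1}(u)/S_i(v)$. Use fresh randomness for each layer. Following parents from $(h,v)$ produces a given walk $v_0,\dots,v_h$ with probability at most
$$\prod_{i=1}^h e^{2\eta}\frac{\mu_{i-1}(v_{i-1})}{\mu_i(v_i)}=\frac{e^{2\eta h}}{\mu_h(v)}\le\frac{e^{0.3}}{w_H(r,v)}.$$

Store the estimates as floating-point numbers of $O(\log n)$ bits, and let $s=|X|$. In the explicit implementation, both summing and sampling are done by scanning the edges, in $\tilde O(\tau sh)$ time.

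In the oracle implementation we use *sweeps*. Order the vertices of positive weight by sampling without replacement, proportionally to $\mu_{i-1}$. Process them in this order, assigning each $u$ to all still unassigned vertices of $N[u]$. A sweep takes $O(s)$ structure operations. It assigns $u\in N[v]$ to $v$ with probability exactly $\mu_{i-1}(u)/S_i(v)$, so one sweep supplies the parents of a layer.

To estimate $S_i(v)$, add a dummy element of weight $2^j$ to the ordering. It precedes all of $N[v]$ with probability $p_j=2^j/(2^j+S_i(v))$. For each $j=0,\dots,hL+1$, run $O(h^2L)$ sweeps. By Hoeffding's inequality, with probability at least $0.99$ all observed frequencies $\hat p_j$, over all layers and vertices, are within $\eta/100$ of their means.

As long as earlier layers are accurate, a nonzero $S_i(v)$ lies in $[1/2,2n^h]$. Then some $p_j$ lies in $[1/3,2/3]$. Choose any $j$ with $\hat p_j\in[1/4,3/4]$ and use the estimate $2^j(1/\hat p_j-1)$, which has the required accuracy. If there is no such $j$, use $0$.

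There are $\tilde O(h^4)$ sweeps. Each ordering can be drawn using integers of $\tilde O(h)$ bits. The total time is $\tilde O(\tau sh^5)$, which is cheap because $h^5=\tilde O(n^{5/12})$. ∎

## 5. The algorithm

**Start.** Find any perfect matching. Put $y=\min_e c(e)$ on the rows and $y=0$ on the columns. If the gap is zero, stop. Otherwise apply Lemma 6 with $\theta$ equal to $K$ times the gap.

**Rounds.** While an unprocessed piece $(X,y,M,\theta)$ exists, put
$$s=|X|,\qquad g=\theta/K,\qquad R=17hg,\qquad t=\lfloor16\alpha s\rfloor,$$
and toss a fair coin to choose a plain round or a jump round. The pieces that the round produces are the *children* of this piece.

**Plain round.** Put $\theta'=g$. Refine to gap at most $\theta'/K$, and decompose with threshold $\theta'$.

**Jump round.**

*J1. Predict a potential.* Choose $r\in X$ uniformly and sample walks by Lemma 7. Let $\pi(v)$ be $y(r)$ plus the signed cost of $W_v$. Here a column-to-row step adds the cost of its edge, a row-to-column step subtracts it, and a stationary step contributes zero. These sums are computed layer by layer. If $W_v$ is undefined or $|\pi(v)-y(v)|>R$, reset $\pi(v)=y(v)$.

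*J2. Measure its accuracy.* Let $\nu$ denote the maximum matching size. For $\Delta\ge0$, let $F_\Delta$ be the set of edges of $G[X]$ with $\sigma_\pi<-\Delta$, and put
$$f(\Delta)=\nu(F_\Delta)+s/2-\nu(G_\pi(X,\Delta)).$$
This function is nonincreasing. Since $\|\pi-y\|\le R$, every edge of $G[X]$ has $\sigma_\pi\ge-2R$, and every edge of $M$ has $\sigma_\pi\le3R$. So $f(3R)=0$.

The *candidates* are $0$, $3R$, and the values $|\sigma_\pi(e)|\le3R$ of certain edges $e$. In the explicit implementation, use all edges of $G[X]$. In the oracle implementation, use the edges among $\lceil s/\alpha\rceil$ independent uniform row–column pairs of $X$. By binary search, find the least candidate $\Delta$ with $f(\Delta)\le2t$.

*J3. Repair locally.* Let $C$ be the vertex set of a maximum matching of $F_\Delta$. Obtain $z$ from $\pi$ as follows: lower the rows outside $C$ by $\Delta$, lower the rows in $C$ by $2R$, and raise the columns in $C$ by $2R$.

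Let $P$ be a maximum matching of $G_\pi(X,\Delta)$ with the edges meeting $C$ removed. Put $x=q$ on $P$ and $x=0$ elsewhere. While some vertex has degree less than $q$, apply Lemma 4 to it with $Q=q+1$ and $\lambda=2\Delta$. Call the resulting potential $z'$.

*J4. Extract a separator.* Put $\lambda_i=2\Delta\Gamma^i$. Let $M_i$ be a maximum matching of $G_{z'}(X,\lambda_i)$, and put $k_i=s/2-|M_i|$. Take the least $j\ge0$ with $k_{j+1}\ge k_j/2$.

Let $U$ be the set of vertices reachable from the $M_{j+1}$-unmatched rows by $M_{j+1}$-alternating paths in $G_{z'}(X,\lambda_{j+1})$. Defer the vertices unmatched by $M_j$, and both ends of every edge of $M_j$ between $U$ and $X\setminus U$. Let $X'$ be the remaining set, and keep the restriction of $M_j$ to it. Add $\lambda_{j+1}/2$ to the potential on $U$.

*J5. Continue.* If $\Delta=0$, declare the state on $X'$ *finished*; there are no children. Otherwise put $\theta'=\Delta/(4h)$. Refine the state on $X'$ from the gap bound $s\lambda_j/2$ to gap at most $\theta'/K$. Then decompose $X'\cap U$ and $X'\setminus U$ separately, with threshold $\theta'$.

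**Union and increments.** When no pieces remain, unite the finished states. Give the deferred vertices potentials one at a time, preserving feasibility; one least-slack query per vertex suffices. Then apply Lemma 4 in $G$ to each deferred row, with $Q=1$ and $\lambda=0$.

## 6. Correctness and the cost of a round

**Lemma 8.** For every outcome of the random choices, a round is well defined and has the following properties.

- (a) It defers vertices only through splits.
- (b) A finished state has gap zero. Edges between different children have slack greater than $\theta'$.
- (c) The potential changes by at most $\theta/4$. If there are children, then $\theta'\le\theta/4$, and each child's graph is a subgraph of $H$.

A round takes $\tilde O(\tau(sZ+\alpha^2s^2q^2))$ expected time.

*Proof.* For a plain round, use Lemmas 5 and 6. The potential changes by at most $8g\le\theta/4$. In either kind of round, the last assertion of (c) follows from the first two: an edge of new slack at most $\theta'$ had old slack at most $3\theta/4$.

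Now consider a jump round.

*Step J3.* The set $C$ covers $F_\Delta$. So edges avoiding $C$ have $\sigma_\pi\ge-\Delta$, while all edges have $\sigma_\pi\ge-2R$. Hence $z$ is feasible.

The edges of $P$ have $z$-slack at most $2\Delta$, and $P$ leaves at most $2f(\Delta)\le4t$ rows unmatched. Thus Lemma 4 applies, and it is used at most $8tq$ times. Afterwards,
$$\deg_x(v)\in\{q,q+1\}\ \text{ for all }v\in X,\qquad \operatorname{supp}x\subseteq G_{z'}(X,2\Delta). \tag{3}$$

*Step J4 is a split.* The integers $k_i$ more than halve until index $j$ is reached, so $j\le L$. Write $k=k_{j+1}$ and $\bar U=X\setminus U$.

Since $M_{j+1}$ is maximum, $|U\cap A|-|U\cap B|=k$. Moreover, no edge of $G_{z'}(X,\lambda_{j+1})$ joins $U\cap A$ to $\bar U\cap B$. By (3),
$$q|U\cap A|\le(q+1)|U\cap B|,\qquad q|\bar U\cap B|\le(q+1)|\bar U\cap A|.$$
As also $|\bar U\cap B|-|\bar U\cap A|=k$, these inequalities give
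$$|U|\ge2qk,\qquad|\bar U|\ge2qk.$$

The matching $M_j$ matches at least $|U\cap A|-k_j$ rows of $U$, all into $U\cap B$. So at most $k_j-k$ of its edges join $U$ to $\bar U$. The number of deferred vertices is therefore at most
$$2k_j+2(k_j-k)\le6k\le\tfrac3q\min(|U|,|\bar U|).$$
This proves (a).

*Separation.* Edges from $U\cap A$ to $\bar U\cap B$ had slack above $\lambda_{j+1}$, and the shift on $U$ lowers it by $\lambda_{j+1}/2$. The other crossing edges gain $\lambda_{j+1}/2$. Edges within either side are unchanged.

So J4 produces a state on $X'$ with gap at most $s\lambda_j/2$, in which all crossing edges have slack at least $\lambda_{j+1}/2$. If $\Delta=0$, the gap is zero. Otherwise refinement changes the potential by at most $4s\lambda_j\le\lambda_{j+1}/8$. Crossing edges then keep slack at least $\lambda_{j+1}/4>\theta'$. With Lemma 6, this proves (b).

*Movement.* Since $\Delta\le3R$, we have $\|z-y\|\le4R$. By Lemma 4,
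$$\|z'-z\|\le\sigma_z(M)\le g+4Rs\le5Rn.$$
The shift and the refinement add at most $\lambda_{j+1}\le6R\Gamma^{L+1}$. The total is at most
$$7R\Gamma^{L+1}=119hg\,\Gamma^{L+1}\le\theta/4.$$
Also $\theta'\le3R/(4h)<13g\le\theta/4$. This proves (c).

*Time.* Refinement needs $O(L^2)$ halvings, because $\lambda_j/\theta'=8h\Gamma^j$. Steps J2 and J4 use $O(L)$ maximum matchings. Listing and sorting the candidates is cheap; in the oracle implementation this uses $1/\alpha=O(n^{1/3})$. It remains to bound the searches in J3.

Let $T$ initially consist of the vertices unmatched by $P$. After each search, add $v^*$ and its $P$-partner, if it has one. Inductively, $T$ contains every vertex whose degree is not $q$, no support edge leaves $T$, and $x$ is unchanged outside $T$. By Lemma 4, a search visits only $T\cup\{v^*\}$. Throughout, $|T|=O(tq)$.

We keep the support inside $T$ sparse. After each search, consider the bit positions $i=0,1,\dots$ in order. While the edges whose $x$-value has bit $i$ set contain a cycle, alternately add and subtract $2^i$ around it. This preserves degrees, nonnegativity and all lower bits, creates no new support edge, and clears bit $i$ on the cycle. One depth-first search handles each bit.

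Afterwards the support in $T$ is a union of $O(\log q)$ forests. Each search therefore takes $\tilde O(\tau tq)$ time, and all searches together take $\tilde O(\tau t^2q^2)$. ∎

**Lemma 9.** At most $3nL/q$ vertices are deferred. If the rounds terminate, the last stage takes $\tilde O(\tau n^2/q)$ expected time and returns an optimal matching and potential.

*Proof.* At each split, charge $3/q$ to every vertex of the smaller part. The set containing a charged vertex at least halves, so each vertex is charged at most $L$ times. This gives the first claim.

By Lemma 8(c), once a piece with threshold $\theta$ has been created, the potential of each of its vertices changes during all later rounds by at most
$$\theta/4+\theta/16+\dots=\theta/3.$$
An edge between sibling pieces of threshold $\theta$ has slack greater than $\theta$ when they are created. It therefore stays feasible. The same holds between the initial pieces.

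Consequently the union of the finished states is a state of gap zero on all non-deferred vertices. Each increment takes $O(n)$ operations, preserves feasibility, and keeps every matching edge at slack zero. The result is a state of gap zero on $G$. ∎

## 7. The number of rounds

Fix a piece with graph $H$ and $s$ vertices. For a subgraph $J\subseteq H$, not necessarily spanning, define
$$\operatorname{loss}(J)=\frac1{s^2}\sum_{u,v\in X}\left(1-\frac{w_J(u,v)}{w_H(u,v)}\right).$$
This is the probability that a uniform walk of $H$, between independent uniform endpoints, is not a walk of $J$. Shrinking $J$ cannot decrease its loss.

Call a round **productive** if every child's graph has loss greater than $\alpha$. A round without children is productive.

**Lemma 10.** Conditional on the past, each round is productive with probability at least $1/5$.

*Proof.* Let $H_1=G_y(X,17g)$. A plain round changes the potential by at most $8g$ and uses threshold $g$. Its children's graphs therefore lie in $H_1$. If $\operatorname{loss}(H_1)>\alpha$, a plain round is productive, and we are done. So assume $\operatorname{loss}(H_1)\le\alpha$, and consider a jump round.

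*The target scale.* Consider all triples $(J,p,\delta)$ such that:

- $J\subseteq H$ has a perfect matching and $\operatorname{loss}(J)\le\alpha$;
- $p$ is feasible on $V(J)$, that is, on all edges of $G[V(J)]$;
- $\delta\ge0$, and $\sigma_p(e)\le\delta$ for every edge $e$ of $J$.

The triple $(H,y,\theta)$ qualifies. There are finitely many graphs $J$, and for each of them minimizing $\delta$ is a linear program bounded below. So we may fix a triple with minimum $\delta$. It is used only in the analysis, and it does not depend on this round's random choices.

A child with loss at most $\alpha$ gives a qualifying triple, so it must have $\theta'\ge\delta$. Put $\Delta_0=(2h+1)\delta$. We claim that the round is productive whenever $\Delta\le\Delta_0$. Indeed, if $\Delta=0$ there are no children. If $0<\Delta\le\Delta_0$, then
$$\theta'\le\frac{2h+1}{4h}\,\delta<\delta.$$

*The prediction is accurate at this scale.* Call $v$ *good* if $W_v$ is a walk of both $H_1$ and $J$, and *bad* otherwise. Let $\beta$ be the number of bad vertices, and let $\mathcal E$ be the event of Lemma 7. The root is uniform, so
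$$\mathbb E[\beta\cdot1_{\mathcal E}]\le2s\big(\operatorname{loss}(H_1)+\operatorname{loss}(J)\big)\le4\alpha s.$$
By Markov's inequality, $\beta\le8\alpha s$ with probability at least $0.49$. Suppose that this happens.

For any potential $\phi$ defined on $W_v$, the signed cost of $W_v$ telescopes to
$$\phi(v)-\phi(r)+\sum_{e\in W_v}\pm\sigma_\phi(e).$$
Let $v$ be good. Taking $\phi=y$ gives $|\pi(v)-y(v)|\le17hg=R$, so $v$ is not reset. Taking $\phi=p$ gives
$$\big|\pi(v)-p(v)-(y(r)-p(r))\big|\le h\delta.$$
Hence $|\sigma_\pi(e)-\sigma_p(e)|\le2h\delta$ for every edge $e$ of $G$ with two good ends.

Since $p$ is feasible, every edge of $F_{\Delta_0}$ has a bad end. Thus $\nu(F_{\Delta_0})\le\beta$.

Now take a perfect matching of $J$. All vertices outside $J$ are bad, so at least
$$|V(J)|/2-\big(\beta-(s-|V(J)|)\big)\ge s/2-\beta$$
of its edges have two good ends. These edges have $\sigma_\pi\le\Delta_0$. Together, the two bounds give
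$$f(\Delta_0)\le2\beta\le t.$$

*Step J2 finds this scale.* If $\Delta_0\ge3R$ or $f(0)\le2t$, then $\Delta\le\Delta_0$ at once. Otherwise, note that $f$ is a right-continuous step function. Its drop at any point is at most the number of edges whose value $|\sigma_\pi|$ equals that point.

Let $\Delta_1>0$ be least with $f(\Delta_1)\le2t$. Just below $\Delta_1$ we have $f\ge2t+1$, whereas $f(\Delta_0)\le t$. So at least $t+1>16\alpha s$ edges have $|\sigma_\pi|\in[\Delta_1,\Delta_0]$. If any of them supplies a candidate, then $\Delta\le\Delta_0$.

In the explicit implementation this is certain. In the oracle implementation there are $s^2/4$ row–column pairs, so it fails with probability at most $e^{-64}$.

Including the coin toss, the round is productive with probability at least $\frac12\cdot0.49\cdot(1-e^{-64})>1/5$. ∎

**Lemma 11.** For each $i\ge0$, the expected number of rounds on pieces with $2^i<s\le2^{i+1}$ is $O(nhL/(2^i\alpha))$.

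*Proof.* Give a piece the score
$$\Phi=\sum_{u,v\in X}\ln\big(1+w_H(u,v)\big).$$
Since $w_H(u,v)\le s^{h-1}$, we have $0\le\Phi\le s^2hL$. For $w\ge1$ and $0\le w'\le w$,
$$\ln(1+w)-\ln(1+w')\ge\frac{w-w'}{2w}.$$
A child's graph $H'$ is a subgraph of $H$, by Lemma 8(c). So its score is at most $\Phi-\frac12s^2\operatorname{loss}(H')$.

Children are disjoint, so a piece in the given size class has at most one child in that class. The pieces of the class therefore form chains. The first pieces of different chains are disjoint, so there are at most $n/2^i$ chains.

Along a chain, the score starts at no more than $4^{i+1}hL$ and never increases. Each productive round, except possibly the last round of the chain, lowers it by at least $4^i\alpha/2$. A chain thus has at most $1+8hL/\alpha$ productive rounds. By Lemma 10, the expected number of rounds in the class is at most five times the expected number of productive ones. ∎

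## 8. Proofs of Theorems 1 and 2

By Lemma 11, the rounds terminate with probability one. By Lemma 9, the output is always optimal. The start is cheap. Summing the round cost of Lemma 8 over the size classes and adding the last stage, we get expected time
$$\tilde O\left(\frac{\tau n^2}{q}+\tau\sum_{i<L}\frac{nh}{2^i\alpha}\Big(2^iZ+\alpha^24^iq^2\Big)\right)=\tilde O\left(\tau\Big(\frac{n^2}{q}+q^5nZ\Big)\right),$$
where we used $h=\tilde O(q)$ and $\alpha=q^{-4}$.

In the oracle implementation, $q=\lceil n^{1/12}\rceil$ and $Z=\sqrt n$. The bound is $\tilde O(\tau n^{23/12})$. This proves Theorem 2 and Corollary 3.

In the explicit implementation, $q=\lceil n^{1/7}\rceil$, $Z=qn^{o(1)}$ and $\tau=\tilde O(m/n)$. The bound is $mn^{6/7+o(1)}$.

It remains to check bit lengths for rational costs. Restart the algorithm whenever the number of rounds exceeds twice the bound on its expectation. This costs a constant factor and makes the number of rounds in each run polynomial.

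Apart from the short auxiliary numbers in Lemmas 5 and 7, all numbers arise from the costs by additions, subtractions, and multiplications and divisions by integers. Each round introduces only $O(L^2)$ divisors, each of $O(L^2)$ bits. So there is a common denominator of polynomial length. By Lemmas 4 and 8(c), all magnitudes are at most $n^{O(1)}K\max_e|c(e)|$. This completes the proof of Theorem 1. ∎

The exponents have not been optimized. The method leaves open a deterministic algorithm and the extension to non-bipartite graphs.

## References

- [AES99] P. K. Agarwal, A. Efrat, M. Sharir. Vertical decomposition of shallow levels in 3-dimensional arrangements and its applications. *SIAM J. Comput.*, 1999.
- [Awe85] B. Awerbuch. Complexity of network synchronization. *J. ACM*, 1985.
- [BEG24] S. Bhore, S. Equbal, R. Gurjar. Geometric bipartite matching is in NC. arXiv:2405.18833.
- [Ber88] D. P. Bertsekas. The auction algorithm: a distributed relaxation method for the assignment problem. *Ann. Oper. Res.*, 1988.
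- [BF26] *Bellman–Ford in almost-linear time.* Preprint, 2026.
- [BNW22] A. Bernstein, D. Nanongkai, C. Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. FOCS 2022.
- [CKL+22] L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
- [Coh97] E. Cohen. Size-estimation framework with applications to transitive closure and reachability. *J. Comput. Syst. Sci.*, 1997.
- [EIK01] A. Efrat, A. Itai, M. J. Katz. Geometry helps in bottleneck matching and related problems. *Algorithmica*, 2001.
- [EK72] J. Edmonds, R. M. Karp. Theoretical improvements in algorithmic efficiency for network flow problems. *J. ACM*, 1972.
- [Epp95] D. Eppstein. Dynamic Euclidean minimum spanning trees and extrema of binary functions. *Discrete Comput. Geom.*, 1995.
- [Fin24] J. T. Fineman. Single-source shortest paths with negative real weights in $\tilde O(mn^{8/9})$ time. STOC 2024.
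- [FT87] M. L. Fredman, R. E. Tarjan. Fibonacci heaps and their uses in improved network optimization algorithms. *J. ACM*, 1987.
- [GRS23] A. Gattani, S. Raghvendra, P. Shirzadian. A robust exact algorithm for the Euclidean bipartite matching problem. NeurIPS 2023.
- [GT89] H. N. Gabow, R. E. Tarjan. Faster scaling algorithms for network problems. *SIAM J. Comput.*, 1989.
- [HK73] J. E. Hopcroft, R. M. Karp. An $n^{5/2}$ algorithm for maximum matchings in bipartite graphs. *SIAM J. Comput.*, 1973.
- [IOO17] Y. Iwata, T. Ogasawara, N. Ohsaka. On the power of tree-depth for fully polynomial FPT algorithms. arXiv, 2017; STACS 2018.
- [KMR+20] H. Kaplan, W. Mulzer, L. Roditty, P. Seiferth, M. Sharir. Dynamic planar Voronoi diagrams for general distance functions and their algorithmic applications. *Discrete Comput. Geom.*, 2020; arXiv:1604.03654.
- [KNS25] A. Karczmarz, W. Nadara, M. Sokołowski. Strongly polynomial parallel work-depth tradeoffs for directed SSSP. arXiv:2510.19780.
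- [Kuh55] H. W. Kuhn. The Hungarian method for the assignment problem. *Naval Res. Logist. Quart.*, 1955.
- [LT80] R. J. Lipton, R. E. Tarjan. Applications of a planar separator theorem. *SIAM J. Comput.*, 1980.
- [OA92] J. B. Orlin, R. K. Ahuja. New scaling algorithms for the assignment and minimum mean cycle problems. *Math. Program.*, 1992.
- [OZ14] L. Orecchia, Z. A. Zhu. Flow-based algorithms for local graph clustering. SODA 2014.
- [RSS25] S. Raghvendra, P. Shirzadian, R. Sowle. Geometric bipartite matching based exact algorithms for server problems. arXiv:2504.06079.
- [Sha13] R. Sharathkumar. A sub-quadratic algorithm for bipartite matching of planar points with bounded integer coordinates. SoCG 2013.
- [SW19] T. Saranurak, D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019.
- [Tar85] É. Tardos. A strongly polynomial minimum cost circulation algorithm. *Combinatorica*, 1985.
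- [Vai89] P. M. Vaidya. Geometry helps in matching. *SIAM J. Comput.*, 1989.
- [vdB+23] J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. FOCS 2023.
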